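# Three-step nilpotent groups need not be C\*-superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two non-isomorphic finitely generated torsion-free nilpotent groups of class 3 with isomorphic group C\*-algebras. This disproves the conjecture that all finitely generated torsion-free nilpotent groups are C\*-superrigid. By a theorem of Eckhardt and Raum, class 3 is the smallest possible. The same method gives non-isomorphic torsion-free ICC groups with property (T) whose reduced C\*-algebras are isomorphic.

## 1. Introduction

A discrete group $G$ is *C\*-superrigid* if $C_r^*(G)\cong C_r^*(H)$ implies $G\cong H$. Ioana, Popa and Vaes [IPV] raised the question whether every torsion-free group has this property.

### Previous results

Torsion-free abelian groups are C\*-superrigid by Scheinberg [Sc]. Eckhardt and Raum [ER] proved the same for finitely generated torsion-free nilpotent groups of class 2. In arbitrary class they recovered the class and the upper central factors from the C\*-algebra, and asked for an extension of their rigidity theorem. Omland [Om] proved that free nilpotent groups of finite rank are C\*-superrigid, and recorded the following conjecture.

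> **Conjecture.** Every finitely generated torsion-free nilpotent group is C\*-superrigid.

The first torsion-free groups that are not C\*-superrigid were found recently by Curda, Hua and Slutsky [CHS]. Their examples are non-amenable free products, including free groups, and their proof uses free absorption. To my knowledge, no amenable torsion-free example was known.

### New results

**Theorem A.** *There are non-isomorphic finitely generated torsion-free nilpotent groups $G$ and $H$, of class $3$ and Hirsch length $22$, with $C^*(G)\cong C^*(H)$. The isomorphism preserves the canonical traces.*

**Theorem B.** *For all $c\ge3$ and $n\ge2$ there are $n$ finitely generated torsion-free nilpotent groups of class $c$ with isomorphic C\*-algebras and pairwise non-isomorphic pro-$2$ completions.*

Together with [Sc] and [ER], this shows that the conjecture holds in class $c$ if and only if $c\le2$.

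**Theorem C.** *There are non-isomorphic finitely presented torsion-free ICC groups with property (T) whose reduced C\*-algebras are isomorphic.*

Connes' rigidity conjecture for the von Neumann algebras of ICC property (T) groups was disproved in [OAI], [Zh] and [An]. I know of no earlier torsion-free counterexample to its C\*-algebraic version.

### Method

Our nilpotent examples can be described in the framework of Echterhoff and Williams [EW]. They describe the C\*-algebra of a central extension $1\to N\to G\to Q\to1$ by separating two kinds of data. The transgression $\widehat N\to H^2(Q,\mathbb T)$ determines the fibres over $\widehat N$. A pointwise trivial cocycle, inflated from $Q_{\rm ab}$, only reglues these fibres by a principal bundle.

Our groups $G$ and $H$ differ by just such a cocycle, of order two (Remark 3.1). We show that the regluing changes the group but not the C\*-algebra.

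The cocycle comes from a line bundle on a torus, and this bundle gives a Morita equivalence between $C^*(G)$ and $C^*(H)$. The underlying twist by theta characteristics is classical. It was used in [An], with a measurable gauge transformation, to obtain isomorphic von Neumann algebras, and it has a finite-group analogue in [EG].

The line bundle has no continuous trivialization. The main new step is to show that its module of sections nevertheless becomes free after induction to $C^*(G)$. We prove this by working in the irrational fibres of Heisenberg subgroups.

**Conventions.** We write $\mathbf e(x)=e^{2\pi ix}$ and $[g,h]=ghg^{-1}h^{-1}$. Group elements are regarded as unitaries in the group C\*-algebra. The symbol $\sim$ denotes Murray–von Neumann equivalence of projections in matrix algebras, possibly of different sizes. The symbol $\simeq$ denotes homotopy through invertible elements. For unitaries this is equivalent to homotopy through unitaries.

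## 2. Twisting a semidirect product by a line bundle

Let $M$ be a free abelian group of finite rank, and let $a_1,b_1,\dots,a_g,b_g$ be part of a basis. Let $\Gamma\le GL(M)$ fix
$$\omega=\sum_i a_i\wedge b_i\in\textstyle\bigwedge^2M .$$
Put $W=\operatorname{Hom}(M,\mathbb R)$ and $\Lambda=\operatorname{Hom}(M,\mathbb Z)$. We view $\omega$ as the form
$$\omega(\xi,\eta)=\sum_i\big(\xi(a_i)\eta(b_i)-\xi(b_i)\eta(a_i)\big)$$
on $W$. The group $\Gamma$ acts on functions on $W$ or $\Lambda$ by $(\gamma F)(\xi)=F(\xi\circ\gamma)$. For $v\in\frac12M$ let $\chi_v(\xi)=\mathbf e(\xi(v))$, so that $\gamma\chi_v=\chi_{\gamma v}$.

For $\lambda\in\Lambda$ put
$$\kappa(\lambda)=\sum_i\lambda(a_i)\lambda(b_i),\qquad \psi(\lambda)=(-1)^{\kappa(\lambda)} .$$
Then $\psi(\lambda+\mu)=\psi(\lambda)\psi(\mu)(-1)^{\omega(\lambda,\mu)}$. Since $\Gamma$ fixes $\omega$, each function $\psi\cdot\gamma\psi$ is a $\{\pm1\}$-valued character of $\Lambda$. It therefore equals $\chi_v|_\Lambda$ for some $v\in\frac12M$, unique modulo $M$. Define
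$$G=M\rtimes\Gamma,\qquad H=\{(v,\gamma)\in\tfrac12M\rtimes\Gamma:\ \chi_v\cdot\gamma\psi=\psi\text{ on }\Lambda\}.\tag{2.1}$$
As the stabilizer of $\psi$, the set $H$ is a subgroup. It is an extension
$$0\to M\to H\xrightarrow{\ \pi\ }\Gamma\to1 .$$

### The Bott projection

Fix once and for all an irrational number $\theta\in(\frac13,\frac23)$, and put $\zeta=\mathbf e(\theta)$.

Let $0<\delta<\frac14$; we will choose it later. Take real continuous functions $\phi_1,\phi_2$ on $\mathbb R$, supported in $[\theta-\delta,\theta+\frac12+\delta]$ and $[\theta+\frac12-\delta,\theta+1+\delta]$ respectively, with $\sum_{j,n}\phi_j(x-n)^2=1$. Put
$$\Theta_j(x,y)=\mathbf e(-xy/2)\sum_{n\in\mathbb Z}\phi_j(x-n)\,\mathbf e(ny).$$
Each sum has at most one nonzero term. Hence the row $\Theta=(\Theta_1,\Theta_2)$ satisfies $\Theta\Theta^*=1$. For $k,l\in\mathbb Z$,
$$\Theta(x+k,y+l)=(-1)^{kl}\,\mathbf e\big((ky-lx)/2\big)\,\Theta(x,y).\tag{2.2}$$
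So $\beta(\mathbf e(x),\mathbf e(y))=\Theta(x,y)^*\Theta(x,y)$ defines a projection $\beta\in M_2(C(\mathbb T^2))$. It has two properties that we will use.

* **(B1)** $\beta(z,1)=R(z)^*R(z)$, where $R(\mathbf e(x))=\Theta(x,0)$ is a continuous row on $\mathbb T$ with $RR^*=1$.
* **(B2)** If $z\notin\mathbf e([\theta-\delta,\theta+\delta])$, then $\beta(z,w)$ does not depend on $w$. Indeed, only $n=0$ contributes when $\theta+\delta<x<\theta+1-\delta$.

For commuting unitaries $u,v$, functional calculus gives a projection $\beta(u,v)$ that depends continuously on $(u,v)$. Let $\otimes$ denote the Kronecker product of matrices with commuting entries, and set
$$\Pi=\beta(a_1,b_1)\otimes\dots\otimes\beta(a_g,b_g)\in M_{2^g}(C^*(M)).$$

**Proposition 2.1.** *If $\Pi\sim1$ over $C_r^*(G)$, then there is a trace-preserving isomorphism $C_r^*(G)\cong C_r^*(H)$.*

*Proof.* Let $\mathcal C=C_b(W)\rtimes_r\Gamma$, with canonical unitaries $u_\gamma$. It contains
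$$C(W/2\Lambda)\rtimes_r\Gamma=C_r^*(\tfrac12M\rtimes\Gamma),$$
where $(v,\gamma)$ corresponds to $\chi_vu_\gamma$. So $\mathcal C$ contains both $C_r^*(G)$ and $C_r^*(H)$. Both of these contain $C^*(M)=C(W/\Lambda)$.

Let $\mathcal L$ be the space of $F\in C_b(W)$ satisfying
$$F(\xi+\lambda)=\psi(\lambda)\,\mathbf e\big(\omega(\lambda,\xi)/2\big)F(\xi)\qquad(\lambda\in\Lambda,\ \xi\in W).$$
If $F,F'\in\mathcal L$, then $\overline FF'\in C(W/\Lambda)$. If $F\in\mathcal L$ and $(v,\gamma)\in H$, then $\chi_v\cdot\gamma F\in\mathcal L$, by (2.1) and the invariance of $\omega$.

Let $\mathbf F=(F_j)$ be the row $\bigotimes_i\Theta(\xi(a_i),\xi(b_i))$. By (2.2) its entries lie in $\mathcal L$. Moreover $\mathbf F\mathbf F^*=1$ and $\mathbf F^*\mathbf F=\Pi$. For $(v,\gamma)\in H$ and $m\in M$,
$$\overline{F_i}\,(\chi_vu_\gamma)\,F_j=\overline{F_i}\,(\chi_v\cdot\gamma F_j)\,u_\gamma\in C_r^*(G),$$
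$$F_i\,(\chi_mu_\gamma)\,\overline{F_j}=\chi_m\,F_i\,\overline{(\chi_v\cdot\gamma F_j)}\;\chi_vu_\gamma\in C_r^*(H).$$
Consequently
$$\mathbf F^*C_r^*(H)\,\mathbf F\subseteq M_{2^g}(C_r^*(G)),\qquad \mathbf F\,M_{2^g}(C_r^*(G))\,\mathbf F^*\subseteq C_r^*(H).$$

By hypothesis there is a column $V$ over $C_r^*(G)$ with $V^*V=1$ and $VV^*=\Pi$. Then $U=\mathbf FV$ is a unitary in $\mathcal C$. The two inclusions give $UC_r^*(G)U^*=C_r^*(H)$.

Both canonical traces are given by the conditional expectation $E:\mathcal C\to C_b(W)$ followed by integration over $W/\Lambda$. For $x\in C_r^*(G)$ put $X=VxV^*$. Then
$$\operatorname{tr}_H(UxU^*)=\int\sum_{i,j}F_i\,E(X_{ij})\,\overline{F_j}=(\operatorname{tr}_G\otimes\operatorname{Tr})(X\Pi)=\operatorname{tr}_G(x).\qquad\square$$

## 3. The nilpotent groups

Let $M=\mathbb Z^{12}$, with the following basis and weights.

| weight | basis vectors |
|---|---|
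| 1 | $e_1,\ e_2,\ p',\ q',\ f_1'',\ f_2''$ |
| 2 | $p,\ q,\ f_1',\ f_2'$ |
| 3 | $f_1,\ f_2$ |

Let $M_0$ be the span of the six unprimed vectors, and put
$$\omega=e_1\wedge f_1+e_2\wedge f_2+p\wedge q .$$
For $i,j\in\{1,2\}$ define endomorphisms of $M$ as follows. Basis vectors that are not listed go to $0$.
$$\begin{aligned}
A_i&:\ e_i\mapsto p,\quad q\mapsto-f_i,\quad q'\mapsto-f_i',\\
B_i&:\ e_i\mapsto q,\quad p\mapsto f_i,\quad p'\mapsto f_i',\\
C_{ij}&:\ e_i\mapsto f_j,\\
S&:\ p'\mapsto p,\quad q'\mapsto q,\quad f_1'\mapsto f_1,\quad f_2'\mapsto f_2,\\
T&:\ f_1''\mapsto f_1',\quad f_2''\mapsto f_2'.
\end{aligned}$$
The maps $A_i,B_i,S,T$ raise weight by one, and $C_{ij}$ raises it by two. One checks on the basis that $S$ and $T$ commute with all $A_i$ and $B_i$, and that
$$A_iA_j=B_iB_j=TS=0,\qquad B_jA_i-A_iB_j=C_{ij}+C_{ji},\qquad ST:f_i''\mapsto f_i .\tag{3.1}$$
Put
$$P_i=1+A_i,\quad Q_i=1+B_i,\quad Z=1+C_{11},\quad s=1+S,\quad t=1+T,$$
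and let $\Gamma=\langle P_1,P_2,Q_1,Q_2,Z,s,t\rangle$.

The elements $s$ and $t$ fix $M_0$ pointwise. For the other generators:

| $\gamma$ | $\gamma\omega-\omega$ | $\kappa(\lambda\circ\gamma)-\kappa(\lambda)$ |
|---|---|---|
| $P_i$ | $p\wedge f_i-p\wedge f_i=0$ | $0$ |
| $Q_i$ | $q\wedge f_i+f_i\wedge q=0$ | $2\lambda(q)\lambda(f_i)$ |
| $Z$ | $f_1\wedge f_1=0$ | $\lambda(f_1)^2\equiv\lambda(f_1)\pmod 2$ |

So Section 2 applies, and the groups (2.1) are
$$G=\langle M,P_1,P_2,Q_1,Q_2,s,t,\ Z\rangle,\qquad H=\langle M,P_1,P_2,Q_1,Q_2,s,t,\ (\tfrac12f_1,Z)\rangle .\tag{3.2}$$

Adjoin a basis vector $o$ of weight $0$. Let $(v,\gamma)$ act on $\mathbb Qo\oplus(M\otimes\mathbb Q)$ by $o\mapsto o+v$ and by $\gamma$ on $M$. This represents $G$ and $H$ faithfully by matrices
$$1+X_1+X_2+X_3,\qquad X_k\text{ raising weight by exactly }k.\tag{3.3}$$
Hence both groups are torsion-free and nilpotent of class at most $3$. The class is exactly $3$, because $[s,[t,f_i'']]=f_i$.

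The weight-one parts of the elements of $\Gamma$ form a lattice of rank $6$. The kernel of the map to this lattice is generated by $Z$ and the commutators, and has rank $4$ by (3.1). So $G$ and $H$ have Hirsch length $12+10=22$.

**Remark 3.1.** There is a homomorphism $\varepsilon:\Gamma\to\mathbb Z/2=\{0,1\}$ such that
$$H=\{(m+\tfrac12\varepsilon(\gamma)f_1,\gamma):m\in M,\ \gamma\in\Gamma\}.$$
Thus $G$ and $H$ are central extensions of the same group by $\mathbb Zf_1$. Their cocycles differ by
$$v(\gamma,\gamma')=\tfrac12\big(\varepsilon(\gamma)+\varepsilon(\gamma')-\varepsilon(\gamma\gamma')\big)f_1 .$$
This cocycle is inflated from $\mathbb Z/2$, so it is pointwise trivial in the sense of [EW]. In the notation of that paper, $C^*(H)\cong\mathcal E_v*C^*(G)$.

## 4. Two homotopies

We begin with a form of the standard rotation trick.

**Lemma 4.1.** *Let $\mathcal A$ be a unital C\*-algebra. Let $h\in\mathcal A$ be positive and let $w\in\mathcal A$ be a unitary with $h\cdot whw^*=0$. Then $wuw^*\simeq u$ for every invertible $u\in1+\overline{h\mathcal Ah}$.*

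*Proof.* Put $D=\overline{h\mathcal Ah}$. Then $DwD=Dw^*D=0$, so
$$\Psi:M_2(D)\to\mathcal A,\qquad \Psi\big((d_{ij})\big)=\sum_{i,j\in\{0,1\}}w^id_{ij}w^{-j}$$
is a \*-homomorphism. Write $u=1+d$. Then $u^{-1}=1+d'$ with $d'=-d+du^{-1}d\in D$.

Let $(E_r)_{r\in[0,1]}$ be a path of projections in $M_2(\mathbb C)$ from $\operatorname{diag}(1,0)$ to $\operatorname{diag}(0,1)$. The path $1+\Psi(d\otimes E_r)$ joins $u$ to $wuw^*$. Its inverse is $1+\Psi(d'\otimes E_r)$. $\square$

Let $\mathcal A_\theta$ be the irrational rotation algebra, the universal C\*-algebra generated by unitaries $a,b$ with $[b,a]=\zeta$. We use three standard facts about it.

* **(R1)** Every nonzero hereditary subalgebra contains a nonzero projection. This holds because $\mathcal A_\theta$ has real rank zero [EE].
* **(R2)** If $r',r$ are projections with $\operatorname{tr}(r')\le\operatorname{tr}(r)$, then $wr'w^*\le r$ for some unitary $w$ [R83].
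* **(R3)** If $r$ is a nonzero projection, then every unitary is homotopic to a unitary in $1+r\mathcal A_\theta r$.

For (R3), recall that $\mathcal A_\theta$ is simple and has stable rank one [EE]. The corner $r\mathcal A_\theta r$ is therefore full and also has stable rank one. For both algebras the group of components of the unitary group is $K_1$ [R87]. The inclusion of a full corner induces an isomorphism on $K_1$.

Fix a nonzero function $k\ge0$ in $C(\mathbb T)$ supported in $\mathbf e([0,\frac13])$. Fix also $k_0\ge0$ in $C(\mathbb T)$ that is nonzero exactly on $\mathbf e((\frac13,\frac23))$. Then $k_0(\zeta)>0$, and
$$k_0(z)\,k(z')\,k(zz')=0\qquad(z,z'\in\mathbb T).\tag{4.1}$$
By (R1), fix a nonzero projection $r\in\overline{k(a)\mathcal A_\theta k(a)}$.

We will use the following observation twice. Let $y$ be a central unitary in a unital C\*-algebra $\mathcal B$, and let $d\in\overline{(y-\zeta)\mathcal B}$. If the functions $g_n\in C(\mathbb T)$ are uniformly bounded and their supports shrink to $\{\zeta\}$, then
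$$\|g_n(y)\,d\|\to0.\tag{4.2}$$
This is clear for $d\in(y-\zeta)\mathcal B$, and the general case follows by approximation.

**Lemma 4.2.** *Let $a,b,x$ be unitaries in a unital C\*-algebra $\mathcal A$. Suppose that $y=[b,a]$ commutes with $a$ and $b$, and that $[x,a]=y$. Then $[x,y]\simeq1$ in $\mathcal A$.*

*Proof.* We first work in the C\*-algebra $\mathcal H$ of the integer Heisenberg group. We also call its generators $a,b$, with central commutator $y$. The quotient of $\mathcal H$ by $I=\overline{(y-\zeta)\mathcal H}$ is $\mathcal A_\theta$. Put $h=k_0(y)k(a)$.

*Claim: $y$ is homotopic in $\mathcal H$ to a product of invertible elements of $1+\overline{h\mathcal Hh}$.*

Use (R2) to cut copies of $r$ off the unit of $\mathcal A_\theta$ until the remainder has trace at most $\operatorname{tr}(r)$. This gives nonzero orthogonal projections $r_1,\dots,r_m$ with sum $1$, and unitaries $w_j$ with $w_jr_jw_j^*\le r$. By (R3) we may multiply $w_j$ on the right by a unitary in $1+r_j\mathcal A_\theta r_j$ so that $w_j\simeq1$.

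Lift $w_j$ to a unitary $W_j\simeq1$ in $\mathcal H$. Lift $w_jr_jw_j^*$ to a self-adjoint element $\rho_j\in\overline{k(a)\mathcal Hk(a)}$. Then $\rho_j'=W_j^*\rho_jW_j$ lifts $r_j$.

Choose maps $g_n:\mathbb T\to\mathbb T$ of degree one such that the supports of $g_n-1$ shrink to $\{\zeta\}$. The unitaries $y_n=g_n(y)$ are central and homotopic to $y$. Put
$$c_{j,n}=1+(y_n-1)\rho_j .$$
For large $n$ the function $g_n-1$ is divisible by $k_0^2$ in $C(\mathbb T)$. Hence $c_{j,n}\in1+\overline{h\mathcal Hh}$. By (4.2),
$$c_{j,n}^*c_{j,n}=c_{j,n}c_{j,n}^*=1+|y_n-1|^2(\rho_j^2-\rho_j)\longrightarrow1 ,$$
so $c_{j,n}$ is invertible for large $n$.

Now expand the product
$$\prod_{j=1}^mW_j^*c_{j,n}W_j=\prod_{j=1}^m\big(1+(y_n-1)\rho_j'\big).$$
We have $\sum_j\rho_j'-1\in I$, and $\rho_i'\rho_j'\in I$ for $i\ne j$. By (4.2), the distance from this product to $y_n$ tends to $0$. Thus for large $n$,
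$$y\simeq y_n\simeq\prod_jW_j^*c_{j,n}W_j\simeq\prod_jc_{j,n}.$$
This proves the claim.

Apply the natural homomorphism $\mathcal H\to\mathcal A$. Since $xax^*=ya$, equation (4.1) gives
$$h\cdot xhx^*=k_0(y)\,k(a)\,k(ya)\,k_0(xyx^*)=0 .$$
By Lemma 4.1, $xc_{j,n}x^*\simeq c_{j,n}$ for each $j$. Therefore $xyx^*\simeq y$. $\square$

**Lemma 4.3.** *Let $a,b,v$ be unitaries in a unital C\*-algebra $\mathcal B$, with $av=va$. Suppose that $p=[b,a]$ is central, and put $q=[b,v]$. If the parameter $\delta$ in the definition of $\beta$ is small enough, then $\beta(p,q)\sim1$ over $\mathcal B$.*

*Proof.* Let $I=\overline{(p-\zeta)\mathcal B}$. We first show that $q\simeq1$ in $\mathcal B/I$.

The images of $a,b$ define a unital homomorphism $\mathcal A_\theta\to\mathcal B/I$. By (R3), $b$ is homotopic in $\mathcal B/I$ to a unitary
$$u\in1+\overline{k(a)(\mathcal B/I)k(a)} .$$
In this quotient $bv$ conjugates $a$ to $\zeta a$, and $k(a)k(\zeta a)=0$ by (4.1). By Lemma 4.1, the homotopy class of $u$ commutes with that of $bv$. Since $u\simeq b$, the classes of $b$ and $v$ commute. So $q\simeq1$ in $\mathcal B/I$.

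Lift the image of $q$ to a unitary $w_0\simeq1$ in $\mathcal B$. Then $d=qw_0^*-1$ lies in $I$. By (4.2) there is $g\in C(\mathbb T)$, equal to $1$ on a neighbourhood $J$ of $\zeta$, with $\|g(p)d\|<1$.

Let $w$ be the unitary part of the invertible element $(1+g(p)d)w_0$. Then $w\simeq1$. Moreover $w=q$ in every irreducible representation in which the scalar $p$ lies in $J$.

Choose $\delta$ with $\mathbf e([\theta-\delta,\theta+\delta])\subseteq J$. By (B2), $\beta(p,q)$ and $\beta(p,w)$ agree in every irreducible representation, so they are equal. Since $p$ is central, a unitary path from $w$ to $1$ gives a path of projections from $\beta(p,w)$ to $\beta(p,1)$. Finally, $\beta(p,1)\sim1$ by (B1). $\square$

## 5. The C\*-algebras are isomorphic

Let $G$ and $H$ be the groups (3.2). By Proposition 2.1, it suffices to show that
$$\Pi=\beta(e_1,f_1)\otimes\beta(e_2,f_2)\otimes\beta(p,q)$$
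is equivalent to $1$ over $C^*(G)$ for some $\delta$.

Let $\mathcal A$ be the commutant of $M_0$ in $C^*(G)$. It contains $a=f_i''$, $b=t$ and $x=ts$. These satisfy
$$[b,a]=[x,a]=f_i',\qquad [x,f_i']=f_i ,$$
and $f_i'$ commutes with $a$ and $b$. By Lemma 4.2, each $f_i$ is joined to $1$ by a path of unitaries commuting with $M_0$.

In the formula for $\Pi$, move $f_1$ to $1$ along such a path. Then do the same with $f_2$. At every moment the six arguments are commuting unitaries, so we obtain a path of projections. With (B1) this gives
$$\Pi\sim\beta(e_1,1)\otimes\beta(e_2,1)\otimes\beta(p,q)\sim\beta(p,q).$$

Now let $\mathcal B\subseteq C^*(G)$ be generated by $a=p'$, $b=s$ and $v=q'$. Then $av=va$, the commutator $[b,a]=p$ is central in $\mathcal B$, and $[b,v]=q$. For small $\delta$, Lemma 4.3 gives $\beta(p,q)\sim1$.

Hence $\Pi\sim1$, and there is a trace-preserving isomorphism $C^*(G)\cong C^*(H)$.

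## 6. The groups are not isomorphic

We show that $\pi:H\to\Gamma$ does not split, and that an isomorphism $G\to H$ would split it. In this section $\Bbbk$ is a field of characteristic $0$.

### The extension does not split

The elements $P_i,Q_i,Z$ preserve both $M_0$ and the span of the primed basis vectors. We write $x^p$, $x^{e_1}$, and so on for the coordinates of a vector $x$.

**Lemma 6.1.** *Let $n\ge1$. Let $D$ be a map from $\langle P_1^n,P_2^n,Q_1^n,Q_2^n,Z^{n^2}\rangle$ to $M_0\otimes\Bbbk$ satisfying $D(gh)=D(g)+gD(h)$. Then*
$$D(Z^{n^2})=n\,D(P_1^n)^p\,f_1 .$$

*Proof.* We have $P_i^n=1+nA_i$ and $Q_i^n=1+nB_i$. Put $x_i=D(P_i^n)$ and $y_i=D(Q_i^n)$. By (3.1),
$$R_{ij}:=[Q_j^n,P_i^n]=1+n^2(C_{ij}+C_{ji}).$$
These elements are central. They satisfy $R_{12}=R_{21}$ and $R_{11}=(Z^{n^2})^2$.

If $g$ and $h$ commute, then $(g-1)D(h)=(h-1)D(g)$. Fix $i$ and put $z=D(R_{ii})$. For $j=1,2$ we get
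$$2n\,x_j^{e_i}f_i=z^{e_j}p-z^qf_j,\qquad 2n\,y_j^{e_i}f_i=z^{e_j}q+z^pf_j .$$
Taking $j\ne i$ gives $z^p=z^q=0$. It follows that $x_j^{e_i}=y_j^{e_i}=0$ for both $j$.

Thus all $x_j$ and $y_j$ lie in the span of $p,q,f_1,f_2$. This subspace is invariant, and every $R_{ij}$ fixes it pointwise. Applying $D$ to $Q_j^nP_i^n=R_{ij}P_i^nQ_j^n$ therefore gives
$$D(R_{ij})=n(B_jx_i-A_iy_j)=n(x_i^pf_j+y_j^qf_i).$$
Comparing the coefficients of $f_2$ in $D(R_{12})=D(R_{21})$ gives $x_1^p=y_1^q$. Hence
$$(1+Z^{n^2})\,D(Z^{n^2})=D(R_{11})=2n\,x_1^pf_1 .$$
The operator $1+Z^{n^2}$ is invertible and sends $f_1$ to $2f_1$. The lemma follows. $\square$

**Corollary 6.2.** *The map $\pi:H\to\Gamma$ has no homomorphic section.*

*Proof.* Suppose it has one. Restrict its translation part to $\langle P_1,P_2,Q_1,Q_2,Z\rangle$ and project to $M_0\otimes\mathbb Q$. By (3.2), the resulting cocycle has $D(P_1)\in M_0$ and $D(Z)\in\frac12f_1+M_0$. But Lemma 6.1 with $n=1$ gives $D(Z)\in\mathbb Zf_1$. $\square$

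### Recognizing the extension

Let $V_M$ be the $\Bbbk$-span of the six basis vectors of weight $1$. We identify $m\in V_M$ with the operator that sends $o$ to $m$ and kills $M$. Let $V_\Gamma$ be the $\Bbbk$-span of $A_1,A_2,B_1,B_2,S,T$, each extended by zero on $o$.

**Lemma 6.3.** *The only six-dimensional subspace of $V_M\oplus V_\Gamma$ consisting of commuting operators is $V_M$.*

*Proof.* Let $Y$ be such a subspace. Let $Y'$ be its projection to $V_\Gamma$, and suppose that $d=\dim Y'>0$. The elements of $Y'$ commute with each other and kill $Y\cap V_M$, which has dimension $6-d$. So the common kernel $K$ of $Y'$ in $V_M$ has codimension at most $d$.

An element $X=\sum_i(\alpha_iA_i+\beta_iB_i)+\sigma S+\tau T$ acts on $V_M$ by
$$e_i\mapsto\alpha_ip+\beta_iq,\qquad p'\mapsto\sigma p+\sum_i\beta_if_i',\qquad q'\mapsto\sigma q-\sum_i\alpha_if_i',\qquad f_i''\mapsto\tau f_i'.$$
If $X\ne0$, this map has rank at least $2$. Hence $d\ge2$.

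Consider the coefficients of $C_{11}$, $C_{22}$ and $ST$ in the commutator of two elements of $Y'$. Their vanishing shows that each of the three pairs
$$(\alpha_1,\beta_1),\qquad(\alpha_2,\beta_2),\qquad(\sigma,\tau)$$
ranges over a space of dimension at most one as $X$ ranges over $Y'$. In particular $d\le3$. Let $Y_0\subseteq Y'$ be the subspace where $\sigma=\tau=0$. Then $\dim Y_0\ge d-1\ge1$.

View $Y_0$ as a space of linear maps $\langle e_1,e_2\rangle\to\langle p,q\rangle$. Let $\mu$ be the codimension of their common kernel $K_1$, and let $\nu$ be the dimension of the sum of their images. The common kernel of $Y_0$ in $V_M$ is
$$K_0=K_1\oplus K_2\oplus\langle f_1'',f_2''\rangle,$$
where $K_2$ has codimension $\nu$ in $\langle p',q'\rangle$. Since $K\subseteq K_0$, we have $\mu+\nu\le d\le3$.

If $\mu=2$, this forces $\nu=1$. If $\mu=1$, choose $e_i\notin K_1$. The images are then spanned by the vectors $\alpha_ip+\beta_iq$, so again $\nu=1$.

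Therefore $\dim Y_0\le\mu\nu=\mu$, and
$$\mu+1\le d\le\dim Y_0+1\le\mu+1 .$$
Equality holds throughout. So $K=K_0$, and $Y'$ contains an element with $(\sigma,\tau)\ne(0,0)$. If $\tau\neq0$, this element does not kill $f_1''$. If $\sigma\ne0$, it does not kill the line $K_2$. Both cases contradict $K=K_0$. $\square$

For a finitely generated torsion-free nilpotent group $L$, let $L_{(i)}$ be the isolator of the $i$-th term of the lower central series, with $L_{(1)}=L$. These subgroups are fully invariant and eventually trivial. Each quotient $L_{(i)}/L_{(i+1)}$ is free abelian of finite rank.

**Lemma 6.4.** *An endomorphism $\alpha$ of $L$ that is surjective on $L/L_{(2)}$ is an automorphism.*

*Proof.* Iterated commutators give an $\alpha$-equivariant homomorphism
$$(L/L_{(2)})^{\otimes i}\to L_{(i)}/L_{(i+1)}$$
with finite cokernel. So $\alpha$ maps a finite-index subgroup of $L_{(i)}/L_{(i+1)}$ onto itself. It therefore has determinant $\pm1$ on $L_{(i)}/L_{(i+1)}$. Being bijective on every such quotient, $\alpha$ is bijective. $\square$

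**Proof of Theorem A.** By Sections 3 and 5, it remains to show that $G\not\cong H$.

Let $L$ be $G$ or $H$. In the notation (3.3), the map $\ell(g)=X_1$ is a homomorphism on $L$. It sends the twelve generators
$$e_1,\ e_2,\ p',\ q',\ f_1'',\ f_2'',\ P_1,\ P_2,\ Q_1,\ Q_2,\ s,\ t$$
to a basis of $V_M\oplus V_\Gamma$.

The remaining generators lie in $L_{(2)}$. Indeed, $p,q,f_i',f_i$ are commutators, while $Z^2=[Q_1,P_1]$ and $(\frac12f_1,Z)^2=f_1[Q_1,P_1]$. So $\ell$ identifies $L/L_{(2)}$ with the same lattice $\mathbb Z^{12}$ for both groups. Likewise $\Gamma/\Gamma_{(2)}=\mathbb Z^{12}/(\mathbb Z^{12}\cap V_M)$.

Since $f_i=[s,[t,f_i'']]$, the group $L_{(3)}$ consists exactly of the elements with $X_1=X_2=0$. The $X_2$-component of $[g,h]$ is $\ell(g)\ell(h)-\ell(h)\ell(g)$. Thus the commutator pairing
$$L/L_{(2)}\times L/L_{(2)}\to L_{(2)}/L_{(3)}$$
is the commutator of operators.

Suppose that $\Phi:G\to H$ is an isomorphism. The induced automorphism of $\mathbb Z^{12}$ preserves commutation, so it preserves $V_M$ by Lemma 6.3. Hence the endomorphism $\alpha=\pi\circ\Phi|_\Gamma$ of $\Gamma$ is surjective on $\Gamma/\Gamma_{(2)}$. By Lemma 6.4 it is an automorphism. Then $\Phi\circ\alpha^{-1}$ is a section of $\pi$, contradicting Corollary 6.2. $\square$

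## 7. Proof of Theorem B

Write $\widehat L$ for the pro-$2$ completion of $L$. We first show that $\widehat G\not\cong\widehat H$.

We use the standard fact that pro-$2$ completion is exact on finitely generated nilpotent groups. In particular, the isolated lower central series of $\widehat L$ has factors $(L_{(i)}/L_{(i+1)})\otimes\mathbb Z_2$. Its commutator maps are the $\mathbb Z_2$-multilinear extensions of those of $L$.

Suppose that $\Phi:\widehat G\to\widehat H$ is an isomorphism. By Lemma 6.3 with $\Bbbk=\mathbb Q_2$, the induced automorphism of $\mathbb Z_2^{12}$ preserves $V_M$. So $\alpha=\widehat\pi\circ\Phi|_{\widehat\Gamma}$ is surjective on $(\Gamma/\Gamma_{(2)})\otimes\mathbb Z_2$. As in Lemma 6.4, its determinant on each factor is a unit of $\mathbb Z_2$. Hence $\alpha$ is an automorphism, and $\widehat H\to\widehat\Gamma$ splits.

By exactness, $\widehat H$ lies in $(\frac12M\otimes\mathbb Z_2)\rtimes\widehat\Gamma$, and the kernel of $\widehat\pi$ is $M\otimes\mathbb Z_2$. As in Corollary 6.2, the splitting gives a cocycle with
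$$D(P_1)\in M_0\otimes\mathbb Z_2,\qquad D(Z)\in\tfrac12f_1+M_0\otimes\mathbb Z_2 .$$
This contradicts Lemma 6.1 over $\mathbb Q_2$.

Let $L[j]$ be the quotient of $L$ by the subgroup generated by all $2^j$-th powers. These finite groups are functorial in $L$, and their inverse limit is $\widehat L$. If $G[j]\cong H[j]$ for every $j$, then König's lemma would give $\widehat G\cong\widehat H$. So $G[j]\not\cong H[j]$ for some $j$.

Now put $N=UT_{c+1}(\mathbb Z)$ and
$$L_i=G^{\,i}\times H^{\,n-i}\times N\qquad(1\le i\le n).$$
These groups have class $c$. By Theorem A, each $C^*(L_i)$ is isomorphic to $C^*(G)^{\otimes n}\otimes C^*(N)$. By the Krull–Remak–Schmidt theorem, the finite groups
$$L_i[j]=G[j]^{\,i}\times H[j]^{\,n-i}\times N[j]$$
are pairwise non-isomorphic. Since $\widehat{L_i}$ determines $L_i[j]$, the completions are pairwise non-isomorphic too. $\square$

## 8. Proof of Theorem C

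Keep $M_0$ and $\omega$ from Section 3. Let $\Sigma\le Sp(M_0,\omega)\cong Sp_6(\mathbb Z)$ be the principal congruence subgroup of level $7$.

Let $\epsilon_0,\dots,\epsilon_3$ be the standard basis of $\mathbb Z^4$. Let $\Delta\le SL_4(\mathbb Z)$ consist of the matrices that fix $\epsilon_0$ and are upper unitriangular modulo $7$. Then $\Delta=\mathbb Z^3\rtimes\Delta_0$, where $\Delta_0$ has finite index in $SL_3(\mathbb Z)$.

Reduction modulo $7$ is injective on finite subgroups, and $GL_4(\mathbb Z)$ has no element of order $7$. So $\Sigma$ and $\Delta$ are torsion-free.

Now let $M=M_0\otimes\mathbb Z^4$, and identify $M_0$ with $M_0\otimes\epsilon_0$. The group $\Gamma=\Sigma\times\Delta$ acts faithfully on $M$ and fixes $\omega$. Let $G$ and $H$ be the corresponding groups (2.1).

*Group properties.* Both groups are extensions of $\Gamma$ by $\mathbb Z^{24}$, so they are torsion-free and finitely presented. An element outside $M$ has infinitely many $M$-conjugates, and a nonzero element of $M$ has an infinite $\Sigma$-orbit. So both groups are ICC.

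Both are lattices in
$$\mathbb R^{24}\rtimes\big(Sp_6(\mathbb R)\times(\mathbb R^3\rtimes SL_3(\mathbb R))\big).$$
This connected linear algebraic group is perfect, and the simple factors of its Levi subgroup have real rank at least $2$. Such a group has property (T) by Wang [Wa]. Hence so do $G$ and $H$.

*The C\*-algebras.* Let $s,t\in\Delta$ be the elementary matrices with $s\epsilon_1=\epsilon_1+\epsilon_0$ and $t\epsilon_2=\epsilon_2+\epsilon_1$. For $m\in M_0$, apply Lemma 4.2 to $a=m\otimes\epsilon_2$, $b=t$ and $x=ts$. It shows that $m\simeq1$ in the commutant of $M_0$ in $C_r^*(G)$.

As in Section 5, move $f_1$, $f_2$ and $q$ to $1$ in turn. This gives
$$\Pi\sim\beta(e_1,1)\otimes\beta(e_2,1)\otimes\beta(p,1)\sim1 .$$
By Proposition 2.1, $C_r^*(G)\cong C_r^*(H)$.

*Non-isomorphism.* Let $N\cong\mathbb Z^{24}$ be a normal subgroup of $G$ or $H$. The groups $\Sigma$ and $\Delta_0$ are torsion-free and Zariski dense in almost simple groups, so they have no nontrivial abelian normal subgroups. The image of $N$ in $\Gamma$ therefore lies in $\mathbb Z^3\le\Delta$, and $N\cap M$ has rank at least $21$.

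The fixed lattice in $M$ of a nontrivial element of this $\mathbb Z^3$ has rank $18$. Since $N$ is abelian, it follows that $N\subseteq M$.

Thus an isomorphism $G\to H$ would map $M$ onto $M$, and $H\to\Gamma$ would split. The restrictions of $P_i^7$, $Q_i^7$ and $Z^{49}$ to $M_0$ lie in $\Sigma$. Restrict the splitting to the group they generate, and project to $M_0\otimes\mathbb Q\epsilon_0$. This gives a cocycle with $D(P_1^7)\in M_0$ and $D(Z^{49})\in\frac12f_1+M_0$, contradicting Lemma 6.1 with $n=7$. $\square$

**A remaining question.** The groups of Theorem A are commensurable. I do not know whether the C\*-algebra of a finitely generated torsion-free nilpotent group determines its rational Mal'cev completion.
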